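\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\6}{\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tw}{\operatorname{Tw}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Hypercomplex structures on\\[3mm]
manifolds of Fujiki class $\mathcal C$}
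\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $(M,I,J,K)$ be a compact hypercomplex manifold, with $(M,I)$
bimeromorphic to a K\"ahler manifold. We prove that the Obata connection
preserves a Riemannian metric, so that $(I,J,K)$ itself is
hyperk\"ahler. If $(M,I)$ is only assumed to satisfy the
$\6\bar\6$-lemma, the same is true in quaternionic dimension at most 2.
In every higher dimension we construct a hypercomplex
$\6\bar\6$-manifold with no holomorphic symplectic form.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

\subsection{Hypercomplex manifolds and Fujiki class $\mathcal C$}

All manifolds in this paper are connected. A {\bf hypercomplex
structure} on a manifold $M$ of real dimension $4n$ is a triple of
integrable complex structures with $IJ=-JI=K$. It gives a 2-sphere of
{\bf induced complex structures} $aI+bJ+cK$, $a^2+b^2+c^2=1$. These are
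parallel for exactly one torsion-free connection $\nabla$, the {\bf Obata
connection} (\cite{Ob}). We call $(M,I,J,K)$ {\bf hyperk\"ahler} when
some quaternionic Hermitian metric is parallel as well.

Verbitsky proved in \cite{V2} that if $M$ is compact and hypercomplex,
and $(M,I)$ has a K\"ahler metric, then $(M,I)$ is holomorphically
symplectic. The Calabi--Yau theorem then produces a hyperk\"ahler
structure $(I,J',K')$, which has no evident relation to $(I,J,K)$. He
called $(I,J,K)$ {\bf exotic} if it is not hyperk\"ahler, and conjectured
that this never happens. For $n=1$ the conjecture follows from Boyer's
classification (\cite{Bo}). For complex tori it was proven by Pipitone
Federico and Verbitsky (\cite{PV}); further evidence is given in \cite{P}.

A compact complex manifold is {\bf of Fujiki class $\mathcal C$} if it is
bimeromorphic to a compact K\"ahler manifold. It is a {\bf
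$\6\bar\6$-manifold} if each $d$-exact form of pure type is
$\6\bar\6$-exact. Manifolds of class $\mathcal C$ are
$\6\bar\6$-manifolds (\cite[\S5]{DGMS}). Gorginyan showed that the
twistor space of a compact hypercomplex manifold is never of class
$\mathcal C$ (\cite{Go}). We impose such conditions on a single twistor
fibre.

\begin{question}
Let $(M,I,J,K)$ be compact and hypercomplex, with $(M,I)$ of class
$\mathcal C$, or merely a $\6\bar\6$-manifold. Is $(M,I)$ holomorphically
symplectic? Is $(M,I,J,K)$ hyperk\"ahler?
\end{question}

For class $\mathcal C$ both answers are positive. This is our main
result.

\begin{theorem}\label{main}
Let $(M,I,J,K)$ be a compact hypercomplex manifold, with $(M,I)$ of
Fujiki class $\mathcal C$. Then $(M,I,J,K)$ is hyperk\"ahler.
\end{theorem}

\begin{proof}
This follows from Theorems \ref{canonical}, \ref{quasi} and \ref{rigid},
as explained in Subsection \ref{steps}.
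\end{proof}

In particular, there are no exotic hypercomplex structures. Together with
the Calabi--Yau theorem (\cite{Bes}), Theorem \ref{main} gives the
following.

\begin{corollary}
A complex structure $I$ of class $\mathcal C$ extends to a hypercomplex
structure $(I,J,K)$ if and only if it is K\"ahler and holomorphically
symplectic. In this case all induced complex structures are K\"ahler.
\qed
\end{corollary}

\begin{remark}
A holomorphically symplectic manifold of class $\mathcal C$ need not be
K\"ahler; examples are obtained by Mukai flops (\cite{Yo}). Thus these
manifolds have no hypercomplex structure. Class $\mathcal C$ also appears
in degenerations. Consider a smooth proper holomorphic family over a
disc, whose fibres $X_t$, $t\neq0$, are irreducible hyperk\"ahler.
According to the recent preprint \cite{Li}, the fibre $X_0$ is of class
$\mathcal C$. Theorem \ref{main} then applies to any hypercomplex
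structure on $X_0$.
\end{remark}

For $\6\bar\6$-manifolds the answer depends on the dimension.

\begin{theorem}\label{ddbar}
Consider compact hypercomplex manifolds $(M,I,J,K)$ with
$\dim_\HH M=n$, such that $(M,I)$ is a $\6\bar\6$-manifold.
\begin{itemize}
\item[(i)] If $n\leq2$, then $(M,I,J,K)$ is hyperk\"ahler.
\item[(ii)] If $(M,I)$ carries a smooth closed semipositive $(1,1)$-form
of rank at least $2n-1$ at one point, then $(M,I)$ is holomorphically
symplectic.
\item[(iii)] For each $n\geq3$ there is an example in which all induced
complex structures satisfy the $\6\bar\6$-lemma, and none is
holomorphically symplectic.
\end{itemize}
\end{theorem}

\begin{proof}
See Subsection \ref{steps} for (i), Section \ref{Scanonical} for (ii),
and Section \ref{Sexample} for (iii).
\end{proof}

We do not know whether the manifolds in (ii) are hyperk\"ahler, or
whether the examples in (iii) can be made simply connected.

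\subsection{Singular HKT metrics and the Obata holonomy}\label{steps}

A quaternionic Hermitian metric is the same as a strictly positive
$(2,0)$-form $\Omega$ on $(M,I)$. It is called {\bf HKT} if
$\6\Omega=0$. The role of $\ii\6\bar\6$ in HKT geometry is played by
$\6\6_J$, where $\6_J=J^{-1}\bar\6J$ (\cite{V1}, \cite{AV}). These
notions are recalled in Section \ref{Sprelim}.

The argument of \cite{V2} starts by averaging a K\"ahler metric to an HKT
metric. On a manifold of class $\mathcal C$ this gives only singular
metrics. We use two kinds of them.

\begin{definition}
Let $M$ be a compact hypercomplex manifold, and $\Omega_0$ a strictly
positive $(2,0)$-form. We call $M$ {\bf quasi-HKT} if both of the
following conditions hold.
\begin{itemize}
\item[(A)] Some connected open subset $U\subset M$ of full measure
carries a complete HKT metric, whose form $\Theta$ satisfies
$\Theta\geq\Omega_0$ and $\int_U\Theta^n\wedge\bar\Omega_0^n<\infty$.
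\item[(B)] There are a smooth $J$-real $\6$-closed $(2,0)$-form $\Omega$
on $M$ and a continuous function $v:M\to[-\infty,\infty)$,
$v\not\equiv-\infty$, such that on the set $\{v>-\infty\}$ the function
$v$ is smooth and $\Omega+\6\6_Jv\geq\Omega_0$.
\end{itemize}
\end{definition}

Rescaling shows that the choice of $\Omega_0$ is irrelevant. A compact
HKT manifold is quasi-HKT, with $U=M$ and $v=0$. The proof of Theorem
\ref{main} has three parts.

\begin{theorem}\label{canonical}
Let $(M,I,J,K)$ be a compact hypercomplex manifold, with $(M,I)$ a
$\6\bar\6$-manifold. Then there is a real function $f$ such that
$\Phi=e^f\Omega_0^n$ is Obata-parallel. In other words, the holonomy lies
in $SL(n,\HH)$. Moreover, $h^{0,1}(M,I)$ is even.
\end{theorem}

\begin{proof} See Section \ref{Scanonical}. \end{proof}

\begin{theorem}\label{quasi}
A compact hypercomplex manifold with $(M,I)$ of class $\mathcal C$ is
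quasi-HKT.
\end{theorem}

\begin{proof} See Section \ref{Squasi}. \end{proof}

\begin{theorem}\label{rigid}
A compact quasi-HKT manifold with $(M,I)$ a $\6\bar\6$-manifold is
hyperk\"ahler.
\end{theorem}

\begin{proof} See Sections \ref{Slemma} and \ref{Srigid}. \end{proof}

Theorem \ref{main} follows at once from Theorems \ref{quasi} and
\ref{rigid}, and Theorem \ref{canonical} is used in the proof of the
latter. The idea of that proof is to represent the class of $\Omega$,
modulo $\6\6_J$-exact forms, by a holomorphic 2-form on the twistor fibre
over $t\in\C P^1$. The representative can be chosen to be a rational
function of $t$. It solves a Monge--Amp\`ere equation with a
complex-valued potential, and an estimate for this equation shows that it
has no poles. Hence it is independent of $t$, which means that it is
parallel. The Calabi--Yau theorem is not used.

Theorem \ref{ddbar} (i) is obtained in the same way. For $n=1$ every
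quaternionic Hermitian metric is HKT. For $n=2$, Grantcharov, Lejmi and
Verbitsky proved that a compact hypercomplex manifold with holonomy in
$SL(2,\HH)$ is HKT if and only if $h^{0,1}$ is even (\cite{GLV}). By
Theorem \ref{canonical}, $M$ is HKT, and Theorem \ref{rigid} applies.

\section{Obata connection and the twistor family}\label{Sprelim}

This section fixes notation for standard material (see \cite{V1},
\cite{AV}, \cite{V4}). Hodge types refer to $I$ unless another complex
structure is indicated.

We let $J$ act on complex forms $\C$-linearly and multiplicatively. It
exchanges $\Lambda^{1,0}$ and $\Lambda^{0,1}$. Given a local frame $e^a$
of $\Lambda^{1,0}$, write
\[
\nabla s=\sum e^a\otimes\nabla'_as+\sum Je^a\otimes\nabla''_as,
\]
and put $\nabla's=\sum e^a\otimes\nabla'_as$,
$\nabla''s=\sum e^a\otimes\nabla''_as$. Since $\nabla$ is torsion-free,
the skew-symmetrizations of $\nabla'$ and $\nabla''$ on $\Lambda^{p,0}$
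are $\6$ and $\6_J=J^{-1}\bar\6J$.

For $t\in\C$, the bundle $(1+tJ)\Lambda^{1,0}$ is the bundle of
$(1,0)$-forms of an induced complex structure $I_t$. We have $I_0=I$,
and we put $I_\infty=-I$. The manifolds $(M,I_t)$ are the fibres of the
holomorphic {\bf twistor projection} $\pi:\Tw(M)\to\C P^1$
(\cite{Kal}). Extending $1+tJ$ multiplicatively, we obtain parallel
isomorphisms $u_t:\Lambda^{p,0}\to\Lambda^{p,0}_{I_t}$.

\begin{claim}\label{twistor}
Let $s$ be a $(p,0)$-form, and $D_t:=\nabla''-t\nabla'$. Then $u_ts$ is
holomorphic on $(M,I_t)$ if and only if $D_ts=0$. Also,
\[
\6_{I_t}(u_ts)=(1+|t|^2)^{-1}u_t(\6+\bar t\6_J)s.
\]
\end{claim}

\begin{proof}
We have $\Lambda^{0,1}_{I_t}=(J-\bar t)\Lambda^{1,0}$, and
\begin{align*}
(1+|t|^2)\nabla(u_ts)
={}&\sum(1+tJ)e^a\otimes u_t(\nabla'_a+\bar t\nabla''_a)s\\
&+\sum(J-\bar t)e^a\otimes u_t(\nabla''_a-t\nabla'_a)s.
\end{align*}
Skew-symmetrize and compare the types.
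\end{proof}

In particular, $\6$ and $\6_J$ are anticommuting differentials. The
operator $\tau s:=J^{-1}\bar s$ on $\Lambda^{*,0}$ is antilinear,
multiplicative and parallel. It satisfies $\tau\6=\6_J\tau$ and
$\tau\6_J=-\6\tau$.

\begin{definition}
A $(2,0)$-form $\eta$ is {\bf $J$-real} if $\tau\eta=\eta$. For any
$(2,0)$-form we put $\Re\eta:=\frac12(\eta+\tau\eta)$. We write
$\eta\geq0$ if $\eta$ is pointwise a sum of forms $e\wedge\tau e$,
$e\in\Lambda^{1,0}$. If it is also non-degenerate, it is {\bf strictly
positive}.
\end{definition}

The rule $e\wedge\tau e\mapsto|e|^2+|\tau e|^2$ is a parallel,
order-preserving identification of $J$-real forms with quaternionic
Hermitian forms on $TM$. By the spectral theorem, a strictly positive
form $\Theta$ and a $J$-real form $\eta$ can be written at any point as
\begin{equation}\label{diagonal}
\Theta=\sum_{j=1}^ne_j\wedge\tau e_j,\qquad
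\eta=\sum_{j=1}^na_j\,e_j\wedge\tau e_j,\qquad a_j\in\R.
\end{equation}
The Hermitian norm of forms associated with $\Theta$ is the one for which
the monomials in $e_j,\tau e_j$ are orthonormal.

Let $R:\Lambda^*(M)\otimes\C\to\Lambda^{*,0}$ be the algebra homomorphism
with $R(e)=R(Je)=e$ for $e\in\Lambda^{1,0}$ (compare \cite{V4}). It is
parallel, hence $R\6=\6R$ and $R\bar\6=\6_JR$. It kills
$(1-J)\Lambda^{1,0}$, and therefore all forms of type $(1,1)$ with
respect to $I_{-1}$. For a real $(1,1)$-form $\omega$, put
$\hat\omega:=-\ii R(\omega)$. This operation takes $\ii e\wedge\bar e$ to
$e\wedge\tau e$, which gives the following version of the averaging
construction of \cite{V2}.

\begin{claim}\label{hat}
Let $\omega$ be a real $(1,1)$-form, and $h$ the corresponding Hermitian
form. Then $\hat\omega$ is $J$-real, and corresponds to
$h+h(J\cdot,J\cdot)$. If $d\omega=0$, then
$\6\hat\omega=\6_J\hat\omega=0$. If $\omega=\ii\6\bar\6f$, then
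$\hat\omega=\6\6_Jf$. \qed
\end{claim}

Thus, for real $f$, the form $\6\6_Jf$ corresponds to a fixed positive
multiple of the average of the Hessian $\nabla df$ over $1,I,J,K$. Its
trace with respect to $\Omega_0$ is a real elliptic operator $\Delta_0$
with no term of order zero. When $M$ is compact, the kernel of $\Delta_0$
consists of constants, by the maximum principle.

Suppose finally that $\Phi=e^f\Omega_0^n$ is parallel, with $f$ real.
Then any compactly supported $(2n-1,0)$-form $\xi$ satisfies
\begin{equation}\label{stokes}
\int\6\xi\wedge\bar\Phi=\int\6_J\xi\wedge\bar\Phi=0.
\end{equation}
The first integrand is exact. The second integral is reduced to the first
by $\tau$, because $\tau\Phi=\Phi$ and $\Phi\wedge\bar\Phi$ is a positive
volume form.

\section{The $\6\bar\6$-lemma and the canonical bundle}\label{Scanonical}

In this section $M$ is compact and hypercomplex, and $(M,I)$ is a
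$\6\bar\6$-manifold. For HKT manifolds with trivial canonical bundle, the
reduction of the holonomy to $SL(n,\HH)$ is due to Verbitsky
(\cite{V3}). Here no HKT metric is available, and we use the Albanese map
instead.

\begin{lemma}\label{exact}
An exact $(1,1)$-form $\xi$ with $R(\xi)=0$ vanishes.
\end{lemma}

\begin{proof}
Write $\xi=\6\bar\6f$. Then $\6\6_Jf=0$, so $f$ is constant.
\end{proof}

\begin{lemma}\label{oneforms}
Every class in $H^1(M,\R)$ contains a unique parallel form.
\end{lemma}

\begin{proof}
By the Hodge decomposition, the class contains a form
$\gamma+\bar\gamma$, with $\gamma$ closed of type $(1,0)$. Then
$\nabla''\gamma=0$, so $\6\gamma=\6_J\gamma=0$, and therefore
$\6\tau\gamma=\6_J\tau\gamma=0$. Lemma \ref{exact} applies to
$d\tau\gamma=\bar\6\tau\gamma$, and shows that
$\tau\gamma=J^{-1}\bar\gamma$ is holomorphic. Hence
$\nabla^{0,1}\bar\gamma=0$, that is, $\nabla'\gamma=0$. Uniqueness holds
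because an exact real 1-form has a zero.
\end{proof}

The space $H$ of parallel real 1-forms is a quaternionic vector space,
say of dimension $q$. Therefore $h^{0,1}=b_1/2=2q$ is even.

\begin{proof}[Proof of Theorem \ref{canonical}]
Write $\nabla\Omega_0^n=\theta\otimes\Omega_0^n$. The form $\theta$ is
real, since $\Omega_0^n$ is fixed by $\tau$. For each $t$, the form
$d\theta$ is the curvature of $\nabla$ on the canonical bundle of
$(M,I_t)$. This connection is compatible with the holomorphic structure,
so the real form $d\theta$ has type $(1,1)$ with respect to every $I_t$.
By Lemma \ref{exact}, $d\theta=0$. By Lemma \ref{oneforms}, a conformal
change of $\Omega_0$ makes $\theta$ parallel. It remains to show that
$\theta=0$.

Let $\tilde M\to M$ be the covering with the group
$\Gamma=H_1(M,\Z)/\text{torsion}$, which is a lattice in
$V:=H^*\cong\HH^q$. Integration of parallel forms gives a
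$\Gamma$-equivariant proper submersion $a:\tilde M\to V$, holomorphic for
all $I_t$. As a smooth bundle it is trivial. Its fibres $F_y$ are compact
of real dimension $4k$, where $k=n-q$.

We have $\theta=d(\ell\circ a)$ for a linear function $\ell$ on $V$, and
the form $\tilde\Phi=e^{-\ell\circ a}\Omega_0^n$ on $\tilde M$ is
parallel. Fix a non-zero constant $(2q,0)$-form $\Psi$ on $V$, and write
$\tilde\Phi=a^*\Psi\wedge\phi$, where $\phi$ is a smooth $(2k,0)$-form.
The restriction of $\phi$ to $F_y$ is a holomorphic volume form,
independent of the choice of $\phi$.

We claim that the cohomology class of $\phi|_{F_y}$ is a polynomial
function of $y$. Take a closed $2k$-form $\xi$ on $\tilde M$, and put
\[
p(y,t)=\int_{F_y}\xi\wedge u_t\phi=\sum_{j=0}^{2k}t^jp_j(y).
\]
The fibre integral of the closed form $\xi\wedge u_t\tilde\Phi$ is
$p(\cdot,t)\,u_t\Psi$. It is closed, so $p(\cdot,t)$ is
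$I_t$-holomorphic. Let $X_b,Y_b$ be the constant vector fields on $V$
dual to a constant coframe $e^b,Je^b$. By Claim \ref{twistor},
\[
Y_bp_j=X_bp_{j-1}\quad\text{for all }j\in\Z,
\]
where $p_j=0$ for $j\notin[0,2k]$. For multi-indices $A,B$ this gives
\[
X^AY^Bp_j=X^{A+B}p_{j-|B|}=Y^{A+B}p_{j+|A|}.
\]
If $|A|+|B|>2k$, one of the last two expressions is zero. So
$p_0=\int_{F_y}\xi\wedge\phi$ is a polynomial, and the claim follows by
Poincar\'e duality.

Consequently $W(y)=\int_{F_y}\phi\wedge\bar\phi$ is a non-zero polynomial
on the real vector space $V$. For $\gamma\in\Gamma$ it satisfies
$W(y+\gamma)=e^{-2\ell(\gamma)}W(y)$. Comparing the terms of top degree,
we find $\ell(\gamma)=0$. Hence $\theta=0$.
\end{proof}

We shall need the following consequence of the $\6\bar\6$-lemma.

\begin{claim}\label{representative}
Let $\xi$ be a $\6$-closed $(2,0)$-form on a $\6\bar\6$-manifold. Then
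$\xi-\6\beta$ is closed, and hence holomorphic, for some $(1,0)$-form
$\beta$.
\end{claim}

\begin{proof}
The form $d\xi$ is exact of type $(2,1)$, so $d\xi=\bar\6\6\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ddbar} (ii)]
Let $\alpha$ be the given form. At some point its kernel contains no
quaternionic line. By Claim \ref{hat}, $\hat\alpha\geq0$ is $\6$-closed,
and strictly positive at this point. Choose a closed form
$\sigma=\hat\alpha-\6\beta$. Then $\sigma^n=c\Phi$ for a constant $c$,
and \eqref{stokes} gives
$c\int\Phi\wedge\bar\Phi=\int\hat\alpha^n\wedge\bar\Phi>0$. So $\sigma$
is symplectic.
\end{proof}

\section{K\"ahler currents and singular HKT metrics}\label{Squasi}

Here we prove Theorem \ref{quasi}. Fix a Hermitian form $\omega_0$ on
$(M,I)$, and take $\Omega_0=\hat\omega_0$.

By Hironaka's theorems, there are a compact K\"ahler manifold
$(X,\omega_X)$, a modification $\mu:X\to(M,I)$ and a proper analytic
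subset $Z\subset M$, such that $\mu$ is an isomorphism over
$U=M\setminus Z$ and $\mu^{-1}(Z)$ is a divisor with simple normal
crossings. Let $\sigma_i$ be the sections defining its components, and
choose Hermitian metrics with $|\sigma_i|^2<e^{-1}$. For large $C$, the
Poincar\'e-type form
\[
\omega=C\omega_X-\sum_i\ii\6\bar\6\log(-\log|\sigma_i|^2)
\]
is a complete K\"ahler metric of finite volume on $U$
(\cite[\S3]{Z}). Increasing $C$, we may assume $\omega\geq\omega_0$.

By Claim \ref{hat}, $\Theta:=\hat\omega\geq\Omega_0$ is an HKT form on
$U$. Its metric dominates the K\"ahler metric, and so is complete. All
eigenvalues of $\omega$ with respect to $\omega_0$ are at least 1, so the
product of any $n$ of them is at most the product of all $2n$. Since $R$
is a smooth bundle map on the compact manifold $M$, we obtain
\[
\Theta^n\wedge\bar\Omega_0^n=(-\ii)^nR(\omega^n)\wedge\bar\Omega_0^n
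\leq C_1|\omega^n|_{\omega_0}\,\omega_0^{2n}\leq C_2\,\omega^{2n}.
\]
The right-hand side is integrable. This proves (A).

A manifold of class $\mathcal C$ carries a {\bf K\"ahler current}, that
is, a closed $(1,1)$-current which dominates a Hermitian form
(\cite[Theorem 3.4]{DP}). By Demailly's regularization theorem
(\cite[Theorem 3.2]{DP}), it can be chosen of the form
$\alpha+\ii\6\bar\6v$, where $\alpha$ is smooth, real and closed, and $v$
is smooth outside a proper analytic subset and has logarithmic poles
along it. After rescaling, this current dominates $\omega_0$. Claim
\ref{hat} now gives (B), with $\Omega=\hat\alpha$. Theorem \ref{quasi} is
proven. \qed

\section{The $\6\6_J$-lemma for singular HKT metrics}\label{Slemma}

On a compact HKT manifold with holonomy in $SL(n,\HH)$, the
$\6\6_J$-lemma follows from the Hodge theory of \cite{V1} (see also
\cite{GLV}). We show that in degree 2 the metric of condition (A) is
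enough.

\begin{proposition}\label{ddJ}
Let $M$ be a compact hypercomplex manifold which satisfies (A) and has a
parallel form $\Phi$ as in Theorem \ref{canonical}. Let $\beta$ be a
smooth $(1,0)$-form on $M$, let $\lambda\in\C$, and suppose that
$\eta=(\6+\lambda\6_J)\beta$ satisfies $\6\eta=\6_J\eta=0$. Then
$\eta=\6\6_Jf$ for some $f\in C^\infty(M,\C)$.
\end{proposition}

\begin{proof}
We work on $U$, with the norms of $\Theta$ and the finite measure
$dm=\Theta^n\wedge\bar\Phi$. Forms which are smooth on $M$ are bounded,
because $\Theta\geq\Omega_0$. Note also that
$\6_J\Theta=\tau\6\Theta=0$.

By completeness, there are $\chi_k\in C^\infty_c(U)$ with
$0\leq\chi_k\leq1$, $\chi_k\to1$ pointwise and $\sup|d\chi_k|\to0$.
Applying \eqref{stokes} to $\chi_k\xi$, we see that
\begin{equation}\label{stokesU}
\int_U(\6+\lambda\6_J)\xi\wedge\bar\Phi=0
\end{equation}
whenever $\xi\in\Lambda^{2n-1,0}(U)$ and $(\6+\lambda\6_J)\xi$ are both
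bounded. For a $(2,0)$-form $\zeta$, define $\tr\zeta$ by
$n\zeta\wedge\Theta^{n-1}=(\tr\zeta)\Theta^n$. Put
$\Delta f=\tr\6\6_Jf$.

\smallskip\noindent{\bf Step 1:} {\it There are
$f_k\in C_c^\infty(U,\C)$ with $\Delta f_k\to\tr\eta$ in $L^2(dm)$.}

Any $(1,0)$-forms $e,e'$ satisfy
$n\,e\wedge\tau e'\wedge\Theta^{n-1}=\langle e,e'\rangle\Theta^n$. Let
$f,h$ be real functions, one of them with compact support. Since
$\6_Jf=\tau\6f$ and $\Delta f$ is real, \eqref{stokes} gives
\[
\int_Uh\,\Delta f\,dm=-\int_U\langle\6h,\6f\rangle\,dm
=-\int_U\langle\6f,\6h\rangle\,dm.
\]
Thus $\Delta$ is a real symmetric elliptic operator. A real function
$h\in L^2(dm)$ orthogonal to $\Delta C_c^\infty(U)$ is therefore smooth,
with $\Delta h=0$. As in \cite{Y}, pairing this equation with
$\chi_k^2h$ gives
\[
\int_U\chi_k^2|\6h|^2dm\leq4\int_Uh^2|\6\chi_k|^2dm\longrightarrow0,
\]
so $h$ is constant. Hence $\Delta C_c^\infty(U,\C)$ is dense among the
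functions with integral zero. Finally, $\int_U\tr\eta\,dm=0$, by
\eqref{stokesU} with $\xi=\beta\wedge\Theta^{n-1}$.

\smallskip\noindent{\bf Step 2:} {\it The forms
$\eta_k=\eta-\6\6_Jf_k$ tend to zero in $L^2(dm)$.}

For $n=1$ this is Step 1. For $n\geq2$, every $(2,0)$-form $\zeta$
satisfies the Hodge--Riemann identity
\begin{equation}\label{HR}
n(n-1)\,\zeta\wedge\tau\zeta\wedge\Theta^{n-2}
=(|\tr\zeta|^2-|\zeta|^2)\,\Theta^n.
\end{equation}
Indeed, for $J$-real forms it is immediate from \eqref{diagonal}. For
$\zeta=\zeta_1+\ii\zeta_2$ with $J$-real $\zeta_1,\zeta_2$, each side is
the sum of its values on $\zeta_1$ and $\zeta_2$.

Now, $\eta_k=(\6+\lambda\6_J)(\beta-\6_Jf_k)$, and the form
$\tau\eta_k\wedge\Theta^{n-2}$ is killed by $\6$ and $\6_J$. By
\eqref{stokesU},
\[
\int_U\eta_k\wedge\tau\eta_k\wedge\Theta^{n-2}\wedge\bar\Phi=0.
\]
Then \eqref{HR} gives $\|\eta_k\|_{L^2}=\|\tr\eta_k\|_{L^2}\to0$.

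\smallskip\noindent{\bf Step 3:} {\it Return to $M$.}

Let $a_1\geq\dots\geq a_n\geq1$ be the eigenvalues of $\Theta$ with
respect to $\Omega_0$. On $(2,0)$-forms we have
$|\cdot|_{\Omega_0}\leq a_1|\cdot|\leq a_1\cdots a_n|\cdot|$. Since $U$
has full measure,
\[
\int_M|\eta_k|_{\Omega_0}\,\Omega_0^n\wedge\bar\Phi
\leq\int_U|\eta_k|\,dm\leq m(U)^{1/2}\|\eta_k\|_{L^2}\longrightarrow0.
\]
So $\6\6_Jf_k\to\eta$ as currents on $M$. Let $\tr_0$ be the trace with
respect to $\Omega_0$, and $G$ the Green operator of
$\Delta_0=\tr_0\6\6_J$ on $M$. This operator is continuous on
distributions and preserves smoothness, and $G\Delta_0f_k-f_k$ is
constant. Passing to the limit in
$\6\6_Jf_k=\6\6_JG\tr_0(\6\6_Jf_k)$, we obtain
$\eta=\6\6_J(G\tr_0\eta)$.
\end{proof}

\section{Holomorphic 2-forms on the twistor fibres}\label{Srigid}

In this section $M$ satisfies the assumptions of Theorem \ref{rigid}. We
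fix $\Omega$ and $v$ as in (B), and the parallel form $\Phi$ given by
Theorem \ref{canonical}. Norms and volumes are taken with respect to
$\Omega_0$. Put
\[
\mathcal A:=\{\Omega+\6\6_Jf\ :\ f\in C^\infty(M,\C)\}.
\]

\begin{proposition}\label{rational}
There is a rational function $s(t)$, with values in a finite-dimensional
space of smooth $(2,0)$-forms, and a constant $c$, such that for all but
finitely many $t$
\[
s(t)\in\mathcal A,\qquad D_ts(t)=0,\qquad s(t)^n=c\,\Phi.
\]
\end{proposition}

\begin{proof}
The $\6\bar\6$-lemma is stable under small deformations (see \cite{AT}),
so it holds on $(M,I_t)$ for small $t$. Since $\Omega$ is $J$-real, we
have $\6_J\Omega=0$, and by Claim \ref{twistor} the form $u_t\Omega$ is
$\6_{I_t}$-closed. Claim \ref{representative} gives a form
$s=\Omega-(\6+\bar t\6_J)\beta$ with $d(u_ts)=0$. Then
$(\6+\bar t\6_J)s=0$ and $D_ts=0$. The second equation implies
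$(\6_J-t\6)s=0$, hence $\6s=\6_Js=0$. By Proposition \ref{ddJ},
$s\in\mathcal A$. We have shown that
\begin{equation}\label{small}
\mathcal A\cap\ker D_t\neq\emptyset\quad\text{for all small }t.
\end{equation}

Consider the direct image $\mathcal F=\pi_*\Omega^2_{\Tw(M)/\C P^1}$ of
the sheaf of relative holomorphic 2-forms. By Grauert's theorems
(\cite[Chapter 10]{GR}), it is coherent, and for all but finitely many
$t$ its fibre is the space of holomorphic 2-forms on $(M,I_t)$. Some twist
$\mathcal F(N\cdot\infty)$ is generated by global sections. Such a
section has the form $u_ts(t)$, where $s(t)$ is holomorphic in $t\in\C$
and has polynomial growth; thus $s(t)$ is a polynomial in $t$. We obtain
polynomials $s^1(t),\dots,s^r(t)$, with smooth $(2,0)$-forms as
coefficients, which span $\ker D_t$ for all but finitely many $t$.

The condition $\sum c_is^i(t)\in\mathcal A$ is a linear equation in the
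quotient of the space of $(2,0)$-forms by the image of $\6\6_J$. It
involves only a finite-dimensional subspace of this quotient, so it is a
finite linear system for the $c_i$, with coefficients polynomial in $t$.
By \eqref{small} it is solvable for infinitely many $t$. Comparing the
ranks of its matrix and its augmented matrix, we see that it has a
solution $c_i(t)\in\C(t)$. Put $s(t)=\sum c_i(t)s^i(t)$.

Finally, $u_t(s(t)^n)$ and $u_t\Phi$ are holomorphic on the compact
manifold $(M,I_t)$, and the second form has no zeros. So
$s(t)^n=c(t)\Phi$, with $c(t)$ constant on $M$. By \eqref{stokes},
$c(t)\int\Phi\wedge\bar\Phi=\int\Omega^n\wedge\bar\Phi$, which does not
depend on $t$.
\end{proof}

The equation $s^n=c\Phi$ is not known to be elliptic, because $s$ is not
known to be positive, or even $J$-real. Nevertheless it bounds $\Re s$ on
a set of definite volume. To see this we use the contact set method of
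Alexandrov, Bakelman and Pucci. It was applied to complex
Monge--Amp\`ere type equations by B\l ocki and Sz\'ekelyhidi (\cite{Bl},
\cite{Sz}), and to the quaternionic equation by Alesker and Shelukhin
(\cite{AS}).

\begin{proposition}\label{ABP}
Given $c\in\C$, there are constants $C,\delta>0$ such that for any
$s\in\mathcal A$ with $s^n=c\Phi$, the set
\[
\{x\in M\ :\ \tfrac12\Omega_0\leq\Re s\leq C\Omega_0\text{ at }x\}
\]
has volume at least $\delta$.
\end{proposition}

\begin{proof}
Every point of $M$ is the centre of a real coordinate ball
$\{|x|\leq1\}$, obtained from a fixed finite atlas by a translation and a
fixed dilation. In these coordinates, for a real function $\psi$,
\[
\6\6_J\psi=P_x(D^2\psi)+Q_x(D\psi),
\]
where $P_x,Q_x$ are uniformly bounded linear maps. Up to a positive
factor, $P_x$ is the averaging over $1,I,J,K$. Therefore,
\begin{equation}\label{symbol}
P_x(S)\geq0\quad\text{and}\quad|S|\leq C_1|P_x(S)|
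\qquad\text{for all symmetric }S\geq0.
\end{equation}
Here and below, the constants do not depend on the ball or on $s$.

Write $\Re s=\Omega+\6\6_Jf$ with $f$ real. The function $w=f-v$ is
continuous with values in $(-\infty,\infty]$, and has a finite minimum.
Take the coordinate ball centred at a minimum point, and put
$\psi=w+\epsilon|x|^2$. Consider the set
\[
\Sigma=\{x:\ |x|<1,\ v(x)>-\infty,\ |D\psi(x)|<\epsilon,\
D^2\psi(x)\geq0\}.
\]
If $p\in\R^{4n}$ and $|p|<\epsilon$, the function $\psi(x)-p\cdot x$ is
greater on the unit sphere than at the centre. Its minimum over the ball
is attained at an interior point where $v$ is finite. This point lies in
$\Sigma$, and $D\psi=p$ there. So $D\psi(\Sigma)$ contains the ball
$B_\epsilon$ of radius $\epsilon$, and the area formula gives
\begin{equation}\label{area}
\operatorname{Vol}(B_\epsilon)\leq\int_\Sigma\det D^2\psi\,dx.
\end{equation}

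If $\epsilon>0$ is small enough, independently of $s$, then (B) implies
that on $\Sigma$
\begin{equation}\label{lower}
\begin{split}
\Re s&\geq\Omega_0+\6\6_Jw\\
&=\Omega_0+P_x(D^2\psi)+Q_x(D\psi)-\epsilon\,\6\6_J|x|^2
\ \geq\ \tfrac12\Omega_0+P_x(D^2\psi).
\end{split}
\end{equation}
In particular, $\Re s\geq\frac12\Omega_0$ on $\Sigma$. At a point of
$\Sigma$, write $s=\Re s+\ii s'$ with $s'$ $J$-real, and let
$b_1,\dots,b_n\in\R$ be the eigenvalues of $s'$ with respect to $\Re s$,
as in \eqref{diagonal}. Then
\[
c\,\Phi=s^n=\prod_{j=1}^n(1+\ii b_j)\cdot(\Re s)^n,
\]
hence $|(\Re s)^n|\leq|c\Phi|$. The eigenvalues of $\Re s$ with respect
to $\Omega_0$ are thus at least $\frac12$ and have bounded product. This
gives $\Re s\leq C\Omega_0$ on $\Sigma$. By \eqref{lower} and
\eqref{symbol}, $D^2\psi$ is uniformly bounded on $\Sigma$. Now
\eqref{area} bounds the volume of $\Sigma$ from below.
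\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $s(t)$ be as in Proposition \ref{rational}. Suppose that it has a
pole at $t_0\in\C P^1$. In the coordinate $z=t-t_0$, or $z=1/t$ if
$t_0=\infty$, write
\[
s=z^{-k}(\eta+O(z)),\qquad k\geq1,\quad\eta\not\equiv0.
\]
The leading term of the equation $D_ts(t)=0$ is $D_{t_0}\eta=0$ for
finite $t_0$, and $\nabla'\eta=0$ for $t_0=\infty$. So $u_{t_0}\eta$,
respectively $J\eta$, is holomorphic on $(M,I_{t_0})$. In both cases
$\eta\neq0$ almost everywhere.

At a point where $\eta\neq0$, the form $\Re(\zeta^{-k}\eta)$ vanishes for
only finitely many $\zeta$ in the unit circle. By Fubini's theorem, we can
fix $\zeta$ such that $\Re(\zeta^{-k}\eta)\neq0$ almost everywhere on
$M$. Let $z=r\zeta$, with $r>0$ tending to zero. Then
$|\Re s|\to\infty$ almost everywhere, so the volume of the set in
Proposition \ref{ABP} tends to zero. This is a contradiction.

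Therefore $s(t)$ has no poles on $\C P^1$, and $s(t)=s$ is independent of
$t$. The equations $(\nabla''-t\nabla')s=0$ give $\nabla s=0$. The form
$\Re s$ is also parallel. By Proposition \ref{ABP} it is strictly
positive at some point, and hence everywhere. The corresponding
quaternionic Hermitian metric is parallel, so $M$ is hyperk\"ahler.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Non-symplectic hypercomplex $\6\bar\6$-manifolds}
\label{Sexample}

It remains to prove Theorem \ref{ddbar} (iii). Our examples are
quaternionic versions of Nakamura's solvmanifolds (\cite{N}). The
observation that such manifolds have a Hodge decomposition for suitable
lattices is due to Kasuya (\cite{Kas}). Hypercomplex solvmanifolds of
this kind are studied in \cite{AB}.

The polynomial $x^4+x+1$ has four distinct non-real roots
$\lambda_1,\bar\lambda_1,\lambda_2,\bar\lambda_2$. No product of two of
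them equals 1. Indeed, if both $\lambda$ and $\lambda^{-1}$ were roots,
we would have $\lambda^3=\lambda$. The lattice
\[
\Xi=\{(p(\lambda_1),p(\lambda_2)):\ p\in\Z[x]\}\subset\C^2
\]
is mapped onto itself by $A=\operatorname{diag}(\lambda_1,\lambda_2)$.
Give $\HH^2=\C^2\oplus\C^2j$ the hypercomplex structure defined by right
multiplications. Then left multiplication by $A$ is a hypercomplex
automorphism of the torus $F=\HH^2/(\Xi\oplus\Xi j)$. For each induced
complex structure, its eigenvalues on $(1,0)$-forms are the four roots.

Let $n\geq3$. Choose $N>0$ such that $\bigl|\log|\nu|\bigr|<2\pi N$ for
all eigenvalues $\nu$ of $A$ on the space of constant complex forms on
$F$. In $\HH^{n-2}=\R^{4n-8}$ take the lattice
$\Gamma=N\Z\oplus\Z^{4n-9}$, and put $\ell(y)=y_1/N$. Define
\[
M=(\HH^{n-2}\times F)/\Gamma,\qquad
\gamma(y,w)=(y+\gamma,A^{\ell(\gamma)}w).
\]
This is a compact hypercomplex manifold of quaternionic dimension $n$,
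fibred over the torus $T=\HH^{n-2}/\Gamma$. Let $\mathcal P$ be the space
of complex forms on $M$ which lift to constant forms on $\HH^n$.

\begin{lemma}\label{dolbeault}
For each induced complex structure $L$, the natural map
$\mathcal P^{p,q}_L\to H^{p,q}_{\bar\6}(M,L)$ is an isomorphism.
\end{lemma}

\begin{proof}
Choose $L$-linear coordinates $z_a$ on $\HH^{n-2}$, and $L$-linear
coordinates $w_b$ on $\HH^2$ which diagonalize $A$. Over a small polydisc
in $T$, the manifold $(M,L)$ is the product of this polydisc and a
complex torus. Hence the forms with coefficients independent of $w$
compute the Dolbeault cohomology locally over $T$. They form a complex of
fine sheaves on $T$, so they also compute it globally.

This complex is a direct sum, over the monomials in $dz,dw,d\bar w$, of
the Dolbeault complexes $\Lambda^{0,*}(T,E_\nu)$. Here $\nu$ is the
eigenvalue of $A$ on the monomial, and $E_\nu$ is the flat line bundle
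whose sections satisfy $f(y+\gamma)=\nu^{-\ell(\gamma)}f(y)$. The
summands with $\nu=1$ contribute exactly $\mathcal P$. A flat line bundle
on a complex torus has no cohomology unless it is holomorphically
trivial. So it suffices to show that a trivial $E_\nu$ has $\nu=1$.

If $f$ is a nowhere zero holomorphic section of $E_\nu$, then $df/f$ is a
holomorphic 1-form on $T$. Thus $f$ is proportional to $e^\phi$, where
$\phi$ is $L$-linear and $e^{\phi(\gamma)}=\nu^{-\ell(\gamma)}$ on
$\Gamma$. The real part of $\phi$ is $-y_1\log|\nu|/N$. A complex linear
functional has the same norm as its real part, so $\|\phi\|<2\pi$. On the
standard basis vectors other than the first, $\phi$ takes values in
$2\pi\ii\Z$, and therefore vanishes. Being complex linear and zero on a
real hyperplane, $\phi$ is zero. Hence $\nu=1$.
\end{proof}

The space $\mathcal P$ consists of closed forms and is stable under
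complex conjugation. By Lemma \ref{dolbeault}, the Fr\"olicher spectral
sequence of $(M,L)$ degenerates at $E_1$, and the Hodge filtration
defines a pure Hodge structure of weight $k$ on
$H^k(M,\C)\cong\mathcal P^k$ for each $k$. These two properties imply the
$\6\bar\6$-lemma (\cite[(5.21)]{DGMS}).

By the same lemma, every holomorphic 2-form on $(M,L)$ is constant and
$A$-invariant. No root of $x^4+x+1$ equals 1, and no product of two roots
does. So such a form contains no terms $dz_a\wedge dw_b$ or
$dw_a\wedge dw_b$. It is pulled back from $T$, and is therefore
degenerate. This proves Theorem \ref{ddbar} (iii). \qed

\end{document}
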